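\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Fix}{\operatorname{Fix}}

\title{Unstable transversely holomorphic flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

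\begin{abstract}
We show that the periodic orbit conjecture fails for transversely holomorphic
flows of complex codimension two, the lowest possible codimension, and we
determine the manifolds which occur as bad sets of such flows.
\end{abstract}

\maketitle

\section{Introduction}

In foliation theory, a classical theorem of D.~B.~A.~Epstein \cite{Ep72} says
that if all orbits of a nonsingular flow on a closed $3$-manifold are circles,
then their lengths are bounded. The periodic orbit conjecture predicted the
same in every dimension. It was disproved by D.~Sullivan and W.~Thurston
\cite{Su} in dimension five, and by Epstein and E.~Vogt \cite{EV} in dimension
four. Does a complex structure transverse to the orbits restore the conjecture?

We first fix the terminology. A foliation is \emph{transversely holomorphic of
codimension $q$} if it is defined by local submersions to $\C^q$ which differ
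on overlaps by biholomorphisms. It is \emph{compact} if all its leaves are
compact. Its \emph{bad set} is then the union of the leaves with infinite
holonomy group. A \emph{flow} is a foliation by oriented real curves. The basic
positive results are collected in the following statement.

\begin{theorem}[Epstein \cite{Ep76}, Vogt \cite{Vo},
Edwards--Millett--Sullivan \cite{EMS}]\label{known}
For a compact foliation $\sF$ of a closed manifold, the following conditions
are equivalent: the volumes of the leaves are bounded; the leaf space is
Hausdorff; the bad set is empty. They hold if $\sF$ has real codimension two.
They also hold if $\sF$ is a holomorphic foliation of a K\"ahler manifold.
\end{theorem}

When these conditions hold, $\sF$ is called \emph{stable}. So compact
transversely holomorphic foliations of closed manifolds are stable for $q=1$,
and the first case in question is $q=2$. Our main result settles this case,
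and with it all the others.

\begin{theorem}\label{main}
There is a simply connected closed real analytic $5$-manifold with a real
analytic, transversely holomorphic flow whose leaves are circles of unbounded
length.

Consequently, for integers $p,q\geq 1$, the following are equivalent:
\begin{itemize}
\item[(i)] every compact transversely holomorphic foliation of a closed
manifold, of codimension $q$ and with leaves of real dimension $p$, is stable;
\item[(ii)] $q=1$.
\end{itemize}
\end{theorem}

We can also say which manifolds are bad sets. Let $N=\C\times\R$ be the
Heisenberg group, with the law
\[
(a,s)(b,t)=\bigl(a+b,\ s+t+\im(\bar ab)\bigr).
\]
The group $U(1)$ acts on it by the automorphisms $\lambda(a,s)=(\lambda a,s)$.
Put $G=N\rtimes U(1)$, which acts on $N=G/U(1)$.

\begin{definition}
A \emph{Nil lattice} is a discrete subgroup $\Gamma\subset G$ which acts freely
and cocompactly on $N$.
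\end{definition}

The orbits of the centre of $N$ make $\Gamma\backslash N$ a Seifert fibred
manifold. In this way one obtains exactly the closed orientable Seifert
manifolds which have nonzero Euler number and an orientable base orbifold of
Euler characteristic zero (see \cite[\S4 and Theorem 5.3]{Sco}).

\begin{theorem}\label{nil}
Consider compact transversely holomorphic flows on closed $5$-manifolds.
\begin{itemize}
\item[(i)] For every Nil lattice $\Gamma$, there is such a flow whose bad set
is a submanifold diffeomorphic to $\Gamma\backslash N$.
\item[(ii)] Conversely, let $D$ be a nonempty compact connected submanifold
without boundary which is open in the bad set of such a flow. Then $D$ is
diffeomorphic to $\Gamma\backslash N$ for some Nil lattice $\Gamma$.
\end{itemize}
\end{theorem}

In \cite{Br}, M.~Brunella proved for $q=1$ that on a closed connected manifold,
one compact leaf with finite holonomy forces all leaves to be of this kind. For
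arbitrary $q$, B.~Sc\'ardua \cite{Sca} obtained one such leaf when the compact
leaves fill a set of positive measure. Th.~M\"uller \cite{Mu} found an unstable
compact holomorphic foliation, but on a noncompact manifold. In codimension
two, L.~Lisboa and J.~Rib\'on \cite{LR} showed that a germ of biholomorphism
with finite orbits has an iterate with a curve of fixed points. Recently
Rib\'on \cite{Ri} proved that a compact holomorphic foliation of codimension
two is stable on some compact invariant analytic subset of codimension at most
one. In our examples the bad set is a transversely complex hypersurface, on
which the flow is stable.

Our leaves are real curves. We do not know whether our holonomy pseudogroups
come from holomorphic foliations of compact complex manifolds, so the
conjecture for such foliations in codimension two is not decided here.
Theorem~\ref{main} shows that a proof of it would have to use the complex
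structure along the leaves.

The mechanism which closes the long orbits is that of Thurston's example in
\cite{Su}. That example admits no transverse complex structure (see the
appendix). We observe that after collapsing a circle factor of its bad set, it
develops into the complex projective plane. Its other end then has the
geometry of a cusp of a ball quotient, and can be closed up by an elliptic
curve. Theorem~\ref{nil}(ii) is obtained by applying the moving leaf argument
of \cite{EMS} on an auxiliary circle bundle.

\section{The Heisenberg group and the projective plane}

In this section, we recall the action of $G$ on $\PP^2=\PP^2(\C)$ which is
familiar from complex hyperbolic geometry (see e.g.\ \cite[Chapter 4]{Go}).
For $(a,s)\in N$ and $\lambda\in U(1)$, set
\begin{equation}\label{action}
\begin{aligned}
(a,s)\cdot[U:W:Y]&=\bigl[U+\bar aW+(\tfrac12|a|^2+is)Y:\ W+aY:\ Y\bigr],\\
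\lambda\cdot[U:W:Y]&=[U:\lambda W:Y].
\end{aligned}
\end{equation}
The first formula defines an action of $N$, because
\[
\tfrac12|a|^2+\bar ab+\tfrac12|b|^2=\tfrac12|a+b|^2+i\im(\bar ab).
\]
Conjugation by $\lambda$ replaces $a$ by $\lambda a$ in it. So $G$ acts on
$\PP^2$ by biholomorphisms. It preserves the affine plane $\C^2=\{Y\neq0\}$,
on which we use the coordinates $u=U/Y$, $w=W/Y$ and the function
\[
\rho(u,w)=|w|^2-2\re u.
\]

\begin{lemma}\label{orbits}
Let $G$ act on $N\times\R$ through the first factor. Then
\[
N\times\R\to\C^2,\qquad (n,t)\mapsto n\cdot(-t/2,0)
\]
is a $G$-equivariant real analytic diffeomorphism, under which $\rho$
corresponds to $t$. In particular, $\rho$ is $G$-invariant, $N$ is simply
transitive on each level set of $\rho$, and every Nil lattice acts freely and
properly on $\C^2$.
\end{lemma}

\begin{proof}
The image of $((a,s),t)$ is $(\frac12|a|^2-\frac t2+is,\ a)$. Hence the inverse
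map is $(u,w)\mapsto((w,\im u),\rho(u,w))$. Equivariance holds since $U(1)$
fixes $(-t/2,0)$.
\end{proof}

Let $\Gamma$ be a Nil lattice. We shall use the following standard facts
\cite[\S4]{Sco}. The subgroup $\Gamma_0=\Gamma\cap N$ is a cocompact lattice
in $N$, and $F=\Gamma/\Gamma_0$ is a finite subgroup of $U(1)$. The
intersection of $\Gamma_0$ with the centre of $N$ is generated by an element
$(0,c)$ with $c>0$. The image $\Lambda$ of $\Gamma_0$ in $\C$ is a lattice.

\begin{example}\label{involution}
Let $\Gamma_0=\Z[i]\times\Z$, and let $\iota\in G$ be the product of
$(0,\frac12)\in N$ and $-1\in U(1)$. Then $\iota$ normalizes $\Gamma_0$ and
$\iota^2=(0,1)$. So $\Gamma=\Gamma_0\cup\Gamma_0\iota$ is a discrete cocompact
subgroup of $G$. The element $(a,s)\iota$ acts on $N$ by
\[
(b,t)\mapsto\bigl(a-b,\ s+t+\tfrac12-\im(\bar ab)\bigr).
\]
A fixed point would give $b=a/2$, and then $s=-\frac12$, whereas $s\in\Z$.
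Thus $\Gamma$ is a Nil lattice, with $F=\{\pm1\}$.
\end{example}

\section{A flow with projective holonomy}

Let $G$ act on $N\times\C$ by
\[
(n\lambda)\cdot(m,y)=\bigl(n\,\lambda(m),\ \lambda^{-1}y\bigr),
\qquad n\in N,\ \lambda\in U(1).
\]
We define $\delta\colon N\times\C\to\PP^2$ by $\delta(n,y)=n\cdot[0:1:y]$.
Explicitly,
\begin{equation}\label{delta}
\delta(a,s,y)=\bigl[\bar a+(\tfrac12|a|^2+is)y:\ 1+ay:\ y\bigr].
\end{equation}
Let $V$ be the real vector field on $N\times\C$ given by
\begin{equation}\label{field}
\dot a=i\bar y,\qquad \dot s=1+\re(ay),\qquad \dot y=i|y|^2y.
\end{equation}

\begin{proposition}\label{submersion}
The map $\delta$ is a $G$-equivariant real analytic submersion. The vector
field $V$ is $G$-invariant, vanishes nowhere, and spans the kernel of
$d\delta$.
\end{proposition}

\begin{proof}
Equivariance under $N$ is clear. Equivariance under $U(1)$ follows from
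$\lambda\cdot[0:1:y]=[0:1:\lambda^{-1}y]$.

Since $\im(\bar a\cdot i\bar y)=\re(ay)$, the first two components of $V$ form
the left invariant vector field on $N$ whose value at the identity is
$(i\bar y,1)$. So $V$ is $N$-invariant and has no zero. The equations
\eqref{field} are also unchanged under
$(a,y)\mapsto(\lambda a,\lambda^{-1}y)$.

By equivariance, it remains to compute $d\delta$ at the points $(0,0,y)$. In
the affine coordinates $x=U/W$, $z=Y/W$, formula \eqref{delta} gives at these
points
\[
\delta^*dx=d\bar a+iy\,ds,\qquad \delta^*dz=dy-y^2\,da.
\]
These forms define a real linear isomorphism from the hyperplane $ds=0$ onto
$\C^2$. This holds for every $y$, including $y=0$. Hence $\delta$ is a
submersion. The values of the two forms on $V$ are $-iy+iy=0$ and
$i|y|^2y-iy^2\bar y=0$.
\end{proof}

Let $G$ act on $S^1=\{e^{i\varphi}\}$ through $U(1)$, with $\lambda$ acting as
multiplication by $\lambda^{-1}$.

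\begin{proposition}\label{product}
The map
\[
\Phi\colon N\times\C^*\to\{\rho>0\}\times S^1,\qquad
\Phi(n,y)=\bigl(\delta(n,y),\ y/|y|\bigr)
\]
is a $G$-equivariant real analytic diffeomorphism. One has
$\rho(\delta(n,y))=|y|^{-2}$ and
$\Phi_*V=\rho^{-1}\,\partial/\partial\varphi$.
\end{proposition}

\begin{proof}
For $y\ne0$ we have $\delta(n,y)=n\cdot(0,1/y)\in\C^2$, which gives the value
of $\rho$. A preimage of $(m,e^{i\varphi})$ must therefore have
$y=\rho(m)^{-1/2}e^{i\varphi}$. For this $y$, the points $m$ and $(0,1/y)$ lie
on the same level set of $\rho$. By Lemma~\ref{orbits} there is a unique
$n\in N$ with $n\cdot(0,1/y)=m$, and it depends analytically on
$(m,e^{i\varphi})$. So $\Phi$ is an analytic diffeomorphism. Both of its
components are equivariant. Along $V$, the map $\delta$ is constant and the
argument of $y$ increases with speed $|y|^2$.
\end{proof}

For a Nil lattice $\Gamma$, put
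\[
M_0=\Gamma\backslash(N\times\C),\qquad
D_\Gamma=\Gamma\backslash(N\times\{0\}).
\]
Then $M_0$ is a real analytic $5$-manifold, and $|y|$ is a proper function on
it. The vector field $V$ descends to $M_0$.

\begin{corollary}\label{local}
The orbits of $V$ form a compact transversely holomorphic flow on $M_0$. An
orbit with $y\neq0$ has minimal period $2\pi/|y|^2$ and trivial holonomy. Every
orbit in $D_\Gamma$ has infinite holonomy.
\end{corollary}

\begin{proof}
Compose $\delta$ with local sections of the covering $N\times\C\to M_0$. By
Proposition~\ref{submersion}, we get local submersions to $\PP^2$ which define
the flow. They differ by elements of $\Gamma$, which act holomorphically.

By Proposition~\ref{product} and Lemma~\ref{orbits}, $M_0\setminus D_\Gamma$
is a principal circle bundle over the complex surface
$\Gamma\backslash\{\rho>0\}$, and $V$ turns its fibres with angular speed
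$|y|^2$. This proves the assertions about the orbits with $y\neq0$.

On $N\times\{0\}$ we have $V=\partial/\partial s$. So the flow for time $c$
takes $(n,0)$ to $(0,c)\cdot(n,0)$, and all orbits in $D_\Gamma$ are closed. In
the transverse coordinates $(x,z)$, the holonomy along the resulting loop is
given by $(0,c)^{-1}$. By \eqref{action}, it is the germ of
\[
(x,z)\mapsto(x-icz,\ z)
\]
at a point of the line $z=0$. This germ has infinite order.
\end{proof}

\section{Closing up the cusp}

In this section, we embed $M_0$ in a closed manifold, in two ways. The end
$|y|\to\infty$ of $M_0$ corresponds to $\rho\to0$. We continue the circle
bundle across $\rho=0$, and we close up the end $\rho\to-\infty$ as in the
usual compactification of a cusp of a ball quotient \cite{He}.

The function $\zeta=\exp(-2\pi u/c)$ identifies the quotient of $\C^2$ by
$(0,c)$ with $\C^*\times\C$. In the coordinates $(\zeta,w)$, the action of $G$
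reads
\begin{align*}
(a,s)\cdot(\zeta,w)&=\Bigl(\zeta\exp\bigl(-\tfrac{2\pi}{c}
(\bar aw+\tfrac12|a|^2+is)\bigr),\ w+a\Bigr),\\
\lambda\cdot(\zeta,w)&=(\zeta,\lambda w).
\end{align*}
It is linear in $\zeta$, so it extends holomorphically over $\zeta=0$. The
quotient of $\C\times\C$ by $\Gamma_0/\langle(0,c)\rangle=\Lambda$ is the total
space $L$ of a holomorphic line bundle over the elliptic curve $E=\C/\Lambda$.
We identify $E$ with the zero section, so that
$L\setminus E=\Gamma_0\backslash\C^2$. The $G$-invariant function
\[
r=|\zeta|\,e^{\pi|w|^2/c}=e^{\pi\rho/c}
\]
is a Hermitian norm on $L$. In particular $r\colon L\to[0,\infty)$ is proper.

The finite group $F$ acts holomorphically on $L$ and preserves $r$. It acts
freely on $S^1$. Hence
\[
M_1=F\backslash(L\times S^1)
\]
is a real analytic $5$-manifold. The images of the circles $\{m\}\times S^1$
form a compact transversely holomorphic flow on it, with finite holonomy
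groups. By Proposition~\ref{product}, $\Phi$ induces an analytic
diffeomorphism
\begin{equation}\label{gluing}
M_0\setminus D_\Gamma\ \cong\ \{r>1\}\subset M_1.
\end{equation}
It respects the oriented leaves. It also respects the transverse complex
structures, since both come from $\C^2$. Let $M_\Gamma$ be the result of gluing
$M_0$ and $M_1$ by \eqref{gluing}.

\begin{proposition}\label{closed}
The space $M_\Gamma$ is a closed real analytic $5$-manifold. It carries a real
analytic, compact, transversely holomorphic flow with bad set $D_\Gamma$. The
lengths of the leaves are unbounded.
\end{proposition}

\begin{proof}
Extend $r$ to a continuous map $M_\Gamma\to[0,\infty]$ by the formula
$r=\exp(\pi/(c|y|^2))$ on $M_0$. Then $M_0=\{r>1\}$ and $M_1=\{r<\infty\}$.
Two points with the same value of $r$ lie both in $M_0$ or both in $M_1$. Any
other two points are separated by $r$. So $M_\Gamma$ is Hausdorff. It is the
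union of the compact sets $\{r\leq2\}\subset M_1$ and $\{r\geq2\}\subset M_0$.

The two flows glue, and the bad set is $D_\Gamma$ by Corollary~\ref{local}.
Fix a Riemannian metric on $M_\Gamma$. On the compact invariant set
$\{|y|\leq1\}\subset M_0$, the norm of $V$ is at least some $\epsilon>0$. Thus
a leaf with $0<|y|\leq1$ has length at least $2\pi\epsilon/|y|^2$.
\end{proof}

\begin{proposition}\label{simply}
Let $\Gamma$ be as in Example~\ref{involution}. Then there is a simply
connected manifold $M\supset M_0$ with all the properties listed in
Proposition~\ref{closed}.
\end{proposition}

\begin{proof}
The involution $\iota$ of $L$ acts freely on $L\setminus E$ by
Lemma~\ref{orbits}, and it acts as $-1$ on $E$. So it has four fixed points.
They are isolated, hence $\iota$ acts as $-1$ on their tangent spaces. Let
$\widehat L$ be the blow-up of $L$ at these points. Then
$S=\widehat L/\iota$ is a smooth complex surface, and
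$\pi\colon\widehat L\to S$ is a double cover branched along four smooth
rational curves.

The surface $S$ is simply connected. Indeed, $L/\iota$ deformation retracts
onto $E/\{\pm1\}\cong\PP^1$. One obtains $S$ from $L/\iota$ by replacing
contractible neighbourhoods of four points with simply connected neighbourhoods
of four rational curves. By van Kampen's theorem, this does not change the
fundamental group.

Let $A$ be the anti-invariant part of $\pi_*\sO_{\widehat L}$, which is a line
bundle on $S$. Let $M_1'\to S$ be the circle bundle of real rays in $A$. Its
fibres form a transversely holomorphic flow with trivial holonomy. Away from
the branch curves, $A$ is the quotient of $\widehat L\times\C$ by $(\iota,-1)$.
Hence $M_1'$ and $M_1$ agree over $\{r>0\}$, and we may glue $M_1'$ to $M_0$ by
\eqref{gluing}. Call the result $M$. The function $r$ is proper on $M_1'$, so
the proof of Proposition~\ref{closed} applies to $M$.

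The complement of $M_1'$ in $M$ is the submanifold $D_\Gamma$, of real
codimension two. So $\pi_1(M_1')\to\pi_1(M)$ is surjective. Since $S$ is simply
connected, $\pi_1(M_1')$ is generated by the class of a fibre. By
Proposition~\ref{product}, a fibre with $r>1$ is the image of a closed curve in
the contractible space $N\times\C$. Therefore $\pi_1(M)$ is trivial.
\end{proof}

\section{Smooth bad sets}

We now show that the Heisenberg group is forced on us. Recall that, for a
compact flow, a leaf has finite holonomy if and only if the lengths of the
nearby leaves are bounded \cite{Ep76}. In that case, by Reeb stability, the
leaf has a saturated neighbourhood which is the suspension of a linear map of
finite order. The next lemma is an elementary case of the moving leaf argument
of \cite{EMS}.

\begin{lemma}\label{moving}
Let $P$ be a manifold, not necessarily compact, with a compact flow. Let
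$B\subset P$ be a compact connected saturated submanifold of codimension at
least two. Assume that the leaves outside $B$ which pass sufficiently close to
$B$ have finite holonomy.
\begin{itemize}
\item[(i)] $B$ has a basis of connected saturated open neighbourhoods.
\item[(ii)] If $B$ carries a closed $1$-form which is positive along the
leaves, then the lengths of the leaves are bounded near $B$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose a Riemannian metric, and parametrize the leaves by arc length. Let $O$
be a small tubular neighbourhood of $B$. The periods are locally bounded at
the points of the compact set $\partial O$, so they are at most some constant
$C$ there. The saturation $K$ of $\partial O$ is then the image of
$[0,C]\times\partial O$. Thus $K$ is compact and disjoint from $B$. The
component $O'$ of $P\setminus K$ which contains $B$ is open, saturated and
contained in $O$. This proves (i).

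For (ii), pull the given form back to a closed form $\beta$ on $O$. If $O$ is
small, $\beta$ is at least some $\epsilon>0$ on the unit tangent vectors of the
oriented leaves. For a leaf $\ell\subset O'\setminus B$, let $k(\ell)$ be the
order of its holonomy group, and put
\[
I(\ell)=k(\ell)\int_\ell\beta.
\]
By Reeb stability, a leaf $\ell'$ close to $\ell$ is homotopic in $O'$ to
$\ell$ traversed $k(\ell)/k(\ell')$ times. So $I$ is locally constant. It is
constant because $O'\setminus B$ is connected. Hence every leaf in
$O'\setminus B$ has length at most $I/\epsilon$. The same bound holds on $B$,
since the period is lower semicontinuous.
\end{proof}

For the rest of this section, let $\sF$ be a compact transversely holomorphic
flow on a closed $5$-manifold, and let $D$ be as in Theorem~\ref{nil}(ii). The
set $D$ is saturated, being open and closed in the bad set. Nearby leaves
outside $D$ have finite holonomy.

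\begin{proposition}\label{hypersurface}
The intersection of $D$ with any local transversal is a smooth complex curve.
In particular $D$ has real dimension three.
\end{proposition}

\begin{proof}
The period is a finite lower semicontinuous function on $D$. By Baire's
theorem, its points of continuity are dense in $D$. Let $m$ be such a point,
$T$ a small transversal through $m$, and $h$ the first return map. Then $h$ is
holomorphic and fixes $D\cap T$ pointwise near $m$. Its germ at $m$ has
infinite order.

Shrink the domain of $h$ so that the analytic set $\Fix(h)$ is connected. Each
iterate of $h$ is then defined on a connected neighbourhood of $\Fix(h)$. By
the identity theorem, the germ of $h$ has infinite order at every point of
$\Fix(h)$. So $\Fix(h)$ lies in the bad set. It follows that
$D\cap T=\Fix(h)$ near $m$, and this is a proper analytic subset of $T$.

Thus the transverse tangent spaces of $D$ are proper complex subspaces at a
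dense set of points, and by continuity at all points. Hence $D$ meets the
transversals in complex submanifolds, of dimension zero or one.

Suppose that the dimension is zero, so that $D$ is a single leaf. By
Lemma~\ref{moving}(i), the first return map $h$ restricts to an automorphism of
a connected open neighbourhood $\Omega$ of $m$ in $T$. Every point of $\Omega$
is periodic, since the leaves are circles. By Baire's theorem, some iterate of
$h$ is the identity on a nonempty open set, and therefore on $\Omega$. This
contradicts the fact that $D$ has infinite holonomy.
\end{proof}

By \cite{Ep72}, the leaves in $D$ are the orbits of a locally free circle
action. So $D$ is a Seifert manifold over a compact orbifold $\Sigma$, which
inherits a complex structure. Write $\chi$ for the orbifold Euler
characteristic of $\Sigma$, and $e$ for the Euler number of $D\to\Sigma$.

\begin{proposition}\label{invariants}
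One has $\chi=0$ and $e\neq0$.
\end{proposition}

\begin{proof}
By Lemma~\ref{moving}(i), we may choose a saturated open neighbourhood $O$ of
$D$ which meets the bad set only in $D$. On each local transversal $T$,
consider the line bundle $K_T(D\cap T)$ of meromorphic $2$-forms with at most a
simple pole along $D\cap T$. The holonomy maps are holomorphic and preserve
$D$. So these bundles define a complex line bundle on $O$, flat along the
leaves. Let $P\to O$ be its circle bundle of real rays. The flow lifts to $P$
by parallel transport.

Over $O\setminus D$ the holonomy groups are finite. So the lifted leaves there
are circles with finite holonomy. Over $D$, the residue map identifies
$B=P|_D$ with the pullback of the unit cotangent bundle of $\Sigma$, for any
conformal orbifold metric. This identification is compatible with holonomy.
Hence the lifted leaves in $B$ are circles too. The submanifold $B$ is compact
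and connected, of codimension two. Thus Lemma~\ref{moving} applies to $(P,B)$.

Let $\eta$ be a connection form for the circle action on $D$. It is positive
along the leaves. The form $d\eta$ comes from a $2$-form on $\Sigma$, whose
integral is a nonzero constant times $e$. Let $\vartheta$ be the pullback to
$B$ of the Levi-Civita connection form. It vanishes along the lifted leaves.
The form $d\vartheta$ also comes from $\Sigma$, and by the Gauss--Bonnet
formula its integral is $\pm2\pi\chi$.

Suppose that $\chi\neq0$ or $e=0$. Since $H^2(\Sigma,\R)=\R$, there are a real
number $b$ and a $1$-form $\gamma$ on $\Sigma$ with
$d\eta+b\,d\vartheta=d\gamma$. Then
\[
\eta+b\,\vartheta-\gamma
\]
is a closed $1$-form on $B$, positive along the leaves. By
Lemma~\ref{moving}(ii), the lifted leaves have bounded length near $B$. They
cover the leaves of $\sF$, which therefore have bounded length near $D$. This
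is impossible, as $D$ lies in the bad set.
\end{proof}

\section{The proof}

It remains to assemble the results above.

\begin{proof}[Proof of Theorem~\ref{main}]
The first assertion is Proposition~\ref{simply}. Let $M$ be the manifold
constructed there. For $p\geq1$ and $q\geq2$, foliate the closed manifold
\[
M\times(S^1)^{p-1}\times\PP^{q-2}
\]
by the submanifolds $\ell\times(S^1)^{p-1}\times\{m\}$, where $\ell$ is a leaf
in $M$ and $m\in\PP^{q-2}$. This foliation is compact and transversely
holomorphic of codimension $q$. Its leaves have dimension $p$ and unbounded
volume. So (i) implies (ii). If $q=1$, the real codimension is two, and (i)
holds by Theorem~\ref{known}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{nil}]
Part (i) is Proposition~\ref{closed}. In part (ii), $D$ is a Seifert manifold
with oriented fibres over an oriented orbifold, by
Proposition~\ref{hypersurface} and the paragraph following it. It has $\chi=0$
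and $e\neq0$ by Proposition~\ref{invariants}. As recalled in the introduction,
such a manifold is diffeomorphic to $\Gamma\backslash N$ for a Nil lattice
$\Gamma$.
\end{proof}

\section{Appendix: Thurston's flow}

Write $y=te^{i\varphi}$, with $t\in\R$. Then $V$ lifts to the vector field
\[
\frac{\partial}{\partial s}+tX_\varphi+t^2\frac{\partial}{\partial\varphi}
\]
on $(\Gamma_0\backslash N)\times S^1\times\R$. Here $X_\varphi$ is the left
invariant vector field on $N$ with value $(ie^{-i\varphi},0)$ at the identity.
Up to normalization, this is Thurston's example \cite{Su} near its bad set.
The orbits with $t\neq0$ have period $2\pi/t^2$, and those with $t=0$ have
period $c$.

This flow has no transversely holomorphic structure. Indeed, the first return
map of an orbit with $t=0$ has infinite order, and it fixes the real
hypersurface $t=0$ of a transversal pointwise. But a holomorphic germ which
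fixes a real hypersurface pointwise is the identity. The passage from
$(t,\varphi)$ to $y$ collapses the circle factor of the bad set. By
Proposition~\ref{submersion}, the complex structure transverse to the long
orbits then extends across it.

\end{document}
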